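\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{context}[thm]{Context}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\MdR}{M_{\mathrm{dR}}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tU}{\widetilde{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\textbf{Holomorphic functions on relative\\ de Rham moduli spaces}}
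\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every holomorphic function on the relative moduli space of
$\SL_2$-local systems of a non-isotrivial algebraic family of pointed curves,
with fixed traces at the marked points, is constant along the fibers. We also
solve Serre's problem for flat bundles of algebraic tori over a smooth affine
variety: such a bundle is Stein if and only if its monodromy is virtually
unipotent. We deduce that, for a non-abelian reductive group, the de Rham moduli
space of a family of curves over an affine base is Stein only when the family is
isotrivial, and that the sixth Painlev\'e equation is the only holomorphic
Hamiltonian system on Okamoto's space. In rank one, we obtain a smooth threefold
with vanishing higher algebraic Hodge cohomology which is not Stein.
\end{abstract}

{\footnotesize 2020 Mathematics Subject Classification: 32E10 (primary),
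14D20, 32L05, 34M55 (secondary)}

\tableofcontents

\section{Introduction}

The Riemann--Hilbert correspondence identifies the moduli space of flat
connections on a smooth projective complex curve (de Rham moduli space) with
the character variety of its fundamental group (Betti moduli space). The
identification is holomorphic, but it is not algebraic. Since the character
variety is affine, the de Rham moduli space is Stein. In rank one and genus one,
this is Serre's example of a Stein algebraic surface all of whose regular
functions are constant.

When the curve moves over a base $S$, the de Rham moduli spaces form a scheme
over $S$. Simpson \cite{Si} showed that its analytification is a flat bundle
with fiber the character variety. The flat sections are the isomonodromic
deformations. If $S$ is affine, then the base and the fiber are both Stein, and
one is led to an instance of Serre's problem \cite{Se}: is the total space
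Stein?

In this paper, we answer this question. For $\SL_2$ and in rank one, we go
further and determine which holomorphic functions the total space can carry.

The rank one case bears on a second problem. Let $Y$ be a smooth algebraic
variety such that the algebraic cohomology groups $H^i(Y,\Omega^j_Y)$ vanish for
all $i>0$ and $j\geq 0$. Is $Y$ Stein? This is the algebraic form of another
question raised in \cite{Se}. We show that the answer is negative for
threefolds.

Here is the earlier work known to us. Serre's problem has a positive answer when
the structure group is a connected complex Lie group \cite{MM}. The first
counterexamples, with fiber $\C^2$, are due to Skoda \cite{Sk} and Demailly
\cite{Dem}. The example of Coeur\'e and Loeb \cite{CL} has base $\C^*$, and its
fiber is a Reinhardt domain acted upon by a hyperbolic element of $\SL_2(\Z)$.
The result closest to ours is Zaffran's \cite{Za}: the flat $(\C^*)^d$-bundle
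over the annulus $1<|z|<e^m$ with monodromy $A\in\GL_d(\Z)$ is Stein if and only
if $m\log\rho\leq 2\pi^2$, where $\rho$ is the larger of the spectral radii of
$A$ and $A^{-1}$. This criterion does not decide the cases studied here. For
instance, the covering annuli of the base of the Legendre family which
correspond to hyperbolic elements have $m\log\rho=\pi^2$, so the bundle is
Stein over each of them. For the phase space of the sixth Painlev\'e equation
\cite{Ok}, Shioda and Takano \cite{ST} proved a uniqueness theorem for
holomorphic Hamiltonian systems, under the assumption that they extend
meromorphically to the fiberwise compactification. Surfaces with vanishing Hodge
cohomology were classified by Mohan Kumar \cite{MK}. Zhang \cite{Zh1,Zh2}
studied the structure of such threefolds and constructed non-affine, non-product
examples, leaving open whether all such threefolds are Stein.

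We now fix the setting. Let $S$ be a smooth connected complex algebraic variety.
If $\pi_1(S)$ acts on an affine variety $X$, then we write $X_S\to S$ for the
associated flat bundle. A smooth family of $r$-pointed curves of genus $g$ over
$S$ gives rise to such an action on the variety $X_a$ of $\SL_2$-characters of
the punctured curve with prescribed traces $a\in\C^r$ around the punctures. The
family is called isotrivial if all its fibers are isomorphic as pointed curves.

\begin{thm}\label{thm:sl2}
Assume that $3g-3+r>0$ and that the family is not isotrivial. Then, for every
$a\in\C^r$, every holomorphic function on $(X_a)_S$ is the pull-back of a
holomorphic function on $S$.
\end{thm}

No growth condition is imposed, either along the fibers or at the boundary of
$S$. For tori we can allow arbitrary monodromy.

\begin{thm}\label{thm:tori}
Let $\pi_1(S)$ act on a lattice $\Lambda$, and set $T=\Hom(\Lambda,\C^*)$. Let
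$\Lambda_0$ be the largest stable sublattice on which all eigenvalues of all
elements of $\pi_1(S)$ are roots of unity.
\begin{enumerate}[(1)]
\item Only characters in $\Lambda_0$ occur in the fiberwise Laurent expansion of
a holomorphic function on $T_S$.
\item If $S$ is affine, then $T_S$ is Stein if and only if the image of
$\pi_1(S)$ in $\GL(\Lambda)$ has a unipotent subgroup of finite index.
\end{enumerate}
\end{thm}

Both proofs start by expanding a function along the fibers in a basis which is
permuted by the monodromy. For tori over annuli, this is also the starting point
of \cite{Za}. For $\SL_2$ we use the bracelets basis, and we deduce from
D.~Thurston's positivity theorem \cite{Th} that the coefficients of a
holomorphic function decay exponentially. The negative logarithms of their
moduli are superharmonic. When $S$ is an algebraic curve, we turn these
superharmonic functions into probability measures which are almost invariant
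under the monodromy (Proposition \ref{prop:almost}). The estimate behind this
step is a vector-valued form of Moser's inequality for the logarithm of a
positive superharmonic function \cite{Mo}, and the passage from small energy to
almost invariance is in the spirit of Brooks \cite{Br}. The dynamics of the
monodromy group then rules out such measures.

Section \ref{sec:appl} states three applications: the Stein property of de Rham
moduli spaces (Theorem \ref{thm:stein}), the uniqueness of the sixth Painlev\'e
equation (Theorem \ref{thm:pvi}), and the threefold mentioned above (Theorem
\ref{thm:hodge}).

We point out two limits of these results. For non-abelian groups other than
$\SL_2$, we decide the Stein property, but we do not determine all holomorphic
functions. Theorem \ref{thm:hodge} concerns algebraic Hodge cohomology, and it
makes no claim about the analytic form of Serre's question.

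\section{Relative Betti moduli spaces}

\subsection{Flat bundles}

All varieties and analytic spaces are complex and reduced. We write $\C[X]$ for
the ring of regular functions on $X$, and $\cO(X)$ for the Fr\'echet space of
holomorphic functions.

\begin{notn}
We denote by $q:\tS\to S$ the universal cover of $S$, and by $\Gamma$ its group
of deck transformations. If $\Gamma$ acts on an affine variety $X$ by algebraic
automorphisms, then $X_S:=(\tS\times X)/\Gamma$.
\end{notn}

We view a holomorphic function on $X_S$ as a function $f\in\cO(\tS\times X)$
such that $f(\gamma\tau,\gamma x)=f(\tau,x)$ for all $\gamma\in\Gamma$.

Suppose that $X=T=\Hom(\Lambda,\C^*)$, and fix a norm $|\cdot|$ on
$\Lambda\otimes\R$. Then $f=\sum_{m\in\Lambda}f_m(\tau)\chi^m$, where $\chi^m$
is the character of $T$ defined by $m$ and $f_m\in\cO(\tS)$. By the uniqueness
of the expansion and Cauchy's inequalities, we have
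\begin{equation}\label{eq:laurent}
f_{\gamma m}(\gamma\tau)=f_m(\tau),\qquad
\sup_{\tau\in L,\ m\in\Lambda}|f_m(\tau)|\,e^{R|m|}<\infty
\end{equation}
for every compact $L\subset\tS$ and every $R>0$.

\subsection{Character varieties and bracelets}

Let $\Sigma$ be a compact oriented surface of genus $g$ with $r$ boundary
components, where $3g-3+r>0$. Let
$X(\Sigma)=\Hom(\pi_1(\Sigma),\SL_2(\C))/\!/\SL_2(\C)$. For $a\in\C^r$, let
$X_a\subset X(\Sigma)$ be the subvariety where the boundary traces are equal to
$a$. We fix a hyperbolic metric on $\Sigma$ with geodesic boundary, and we
denote by $\ell(c)$ the length of the geodesic in the class of a closed curve
$c$.

\begin{defn}
A multicurve is a formal sum $b=\sum_i k_ic_i$, taken up to isotopy, where the
$k_i$ are positive integers and the $c_i$ are disjoint, pairwise non-isotopic,
non-contractible simple closed curves. The empty sum is allowed. We set
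\[
\theta_b(\rho)=\prod_i\tr\rho(c_i^{k_i}),\qquad
\ell(b)=\sum_i k_i\ell(c_i),\qquad
w(b)=\prod_i2\cosh\frac{k_i\ell(c_i)}{2}.
\]
The functions $\theta_b\in\C[X(\Sigma)]$ are called bracelets. We denote by
$\cB$ the set of multicurves with no component parallel to the boundary.
\end{defn}

Note that $w(b)\geq e^{\ell(b)/2}$. The pure mapping class group acts on $X_a$
and on $\cB$, and $\theta_{\gamma b}(\gamma x)=\theta_b(x)$. We use the
following known results.

\begin{prop}\label{prop:known}
\begin{enumerate}[(a)]
\item The bracelets form a basis of $\C[X(\Sigma)]$, and those with $b\in\cB$
restrict to a basis of $\C[X_a]$.
\item Write $\theta_b\theta_{b'}=\sum_{b''}n_{b''}\theta_{b''}$ in
$\C[X(\Sigma)]$. Then the $n_{b''}$ are integers, and
\[
\sum_{b''}|n_{b''}|\,w(b'')=w(b)\,w(b').
\]
\item The number of $b\in\cB$ with $\ell(b)\leq t$ is $O(t^{6g-6+2r})$ as
$t\to\infty$.
\end{enumerate}
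\end{prop}

\begin{proof}
(a) The products $\prod_i(\tr\rho(c_i))^{k_i}$ form a basis of $\C[X(\Sigma)]$
\cite{CM}, and the bracelets are obtained from them by a unitriangular change of
basis. Hence the $\theta_b$ with $b\in\cB$ form a basis over the polynomial ring
in the boundary traces. The second assertion follows, because the
scheme-theoretic fiber over $a$ is reduced; see \cite{Wh,FKL}.

(b) Thurston \cite{Th} proves that the structure constants of the bracelets in
the twisted skein algebra are non-negative integers. This is the algebra of
functions on the $\SL_2$-local systems on the unit tangent bundle of $\Sigma$
with monodromy $-1$ around the fiber. A spin structure identifies it with
$\C[X(\Sigma)]$ and sends each twisted bracelet to $\pm\theta_b$ \cite{Ba}. Thus
the twisted structure constants are the $|n_{b''}|$. The hyperbolic metric
defines a twisted local system, on which the bracelet indexed by $b$ takes the
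value $w(b)$. The identity follows by evaluating at this point.

(c) The set $\cB$ is the set of integral points of the space of measured
laminations, which has dimension $6g-6+2r$. The length function is comparable to
a norm in Dehn--Thurston coordinates; see \cite{FLP}.
\end{proof}

\subsection{Monodromy of families of curves}

A smooth family of $r$-pointed curves of genus $g$ over $S$ determines a
homomorphism from $\Gamma$ to the pure mapping class group. Therefore $\Gamma$
acts on $X_a$, on $\cB$, and on the sphere $\PML$ of projective measured
laminations. The natural map $\cB\setminus\{\emptyset\}\to\PML$ is equivariant.
The next lemma is well known.

\begin{lemma}\label{lem:monodromy}
If $S$ is a curve and the family is not isotrivial, then there is no
$\Gamma$-invariant probability measure on $\PML$.
\end{lemma}

\begin{proof}
By Shiga's theorem \cite{Sh}, the monodromy group is infinite and irreducible.
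By \cite{MP}, either it contains two pseudo-Anosov classes with disjoint fixed
point sets in $\PML$, or it has a subgroup of finite index generated by a
pseudo-Anosov class $\varphi$.

Suppose that we are in the second case. After a finite base change, we may
assume that the monodromy lies in $\langle\varphi\rangle$ and that the family
extends to a family of stable curves over the compactification $\overline S$.
The monodromy around a singular fiber would be a nontrivial multitwist, so all
the fibers are smooth. We obtain a nonconstant holomorphic map from
$\overline S$ to the quotient of Teichm\"uller space by $\langle\varphi\rangle$.
This quotient has the homotopy type of a circle, so its Weil--Petersson K\"ahler
form is exact. This contradicts Stokes' theorem.

We are thus in the first case. A pseudo-Anosov class acts on $\PML$ with
north--south dynamics \cite{Iv}, so a probability measure invariant under it is
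supported on its two fixed points. The lemma follows.
\end{proof}

\section{Applications to de Rham moduli spaces}\label{sec:appl}

This section contains the statements of the applications. They are proved in
\S\ref{sec:proofappl}.

\subsection{The Stein property}

Let $C\to S$ be a smooth projective morphism with connected fibers, and let $G$
be a connected reductive group. We denote by $\MdR(C/S,G)$ the relative moduli
space of principal $G$-bundles with flat connection. By \cite[\S\S7, 9]{Si},
there is a biholomorphism over $S$
\begin{equation}\label{eq:RH}
\MdR(C/S,G)\simeq\bigl(\Hom(\pi_1(C_s),G)/\!/G\bigr)_S .
\end{equation}

\begin{thm}\label{thm:stein}
Assume that $S$ is affine.
\begin{enumerate}[(1)]
\item Let $C\to S$ be a family of curves of genus $g\geq2$, and let $G$ be
non-abelian. Then $\MdR(C/S,G)$ is Stein if and only if the family is
isotrivial.
\item Let $A\to S$ be an abelian scheme. Then $\MdR(A/S,\mathbb G_m)$ is Stein
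if and only if the monodromy on $H_1(A_s,\Z)$ is finite.
\end{enumerate}
\end{thm}

\subsection{The sixth Painlev\'e equation}

\begin{context}\label{ctx:pvi}
Let $S=\mathbb P^1\setminus\{0,1,\infty\}$, with coordinate $t$. Fix arbitrary
values of the parameters of the sixth Painlev\'e equation, and let $M\to S$ be
Okamoto's family of spaces of initial conditions \cite{Ok}.
\end{context}

The morphism $M\to S$ is smooth with connected two-dimensional fibers, and it
carries a relative symplectic form $\omega$. The usual phase space
$\C^2\times S$ is a Zariski open subset of $M$. By \cite{IIS}, $M$ is a relative
moduli space of stable parabolic connections of rank two with poles at
$0,1,t,\infty$. Moreover, the Riemann--Hilbert map $M\to(X_a)_S$, with
$(g,r)=(0,4)$, is holomorphic, and on each fiber it is the minimal resolution of
the normal affine cubic surface $X_a$.

By a holomorphic Hamiltonian system on $M$ we mean a holomorphic vector field
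which lifts $\partial/\partial t$ and whose local flow preserves $\omega$. The
sixth Painlev\'e equation defines such a system.

\begin{thm}\label{thm:pvi}
Every holomorphic function on $M$ is a function of $t$. The sixth Painlev\'e
equation is the only holomorphic Hamiltonian system on $M$.
\end{thm}

\begin{remark}
This removes the meromorphy assumption from the uniqueness theorem of \cite{ST}.
Both assertions fail over every simply connected open subset of $S$, where the
traces of the monodromy are single-valued and can be added to the Hamiltonian.
\end{remark}

\subsection{Threefolds with vanishing Hodge cohomology}

Let $E\to S=\mathbb P^1\setminus\{0,1,\infty\}$ be the Legendre family
$y^2=x(x-1)(x-t)$, and set $Y=\MdR(E/S,\mathbb G_m)$. This is the universal
vector extension of $E$. It is a smooth quasiprojective threefold.

\begin{thm}\label{thm:hodge}
The algebraic cohomology groups $H^i(Y,\Omega^j_Y)$ vanish for all $i>0$ and
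$j\geq0$. Every holomorphic function on $Y$ is a function of $t$. In particular,
$Y$ is not Stein.
\end{thm}

Products of $Y$ with affine spaces are non-Stein varieties with vanishing higher
Hodge cohomology in every dimension at least three.

\section{Superharmonic functions and almost invariant measures}

This section contains the analytic part of the proofs. The algebraicity of $S$
enters through Lemma \ref{lem:cutoff}.

\begin{context}
Here $S$ is a smooth connected algebraic curve. We fix a conformal metric on $S$
and pull it back to $\tS$. Gradients, Laplacians and integrals refer to this
metric. For an open subset $U\subset S$, we set $\tU=q^{-1}(U)$.
\end{context}

\subsection{Cut-off functions}

\begin{lemma}\label{lem:cutoff}
Let $D\subset S$ be closed and discrete, let $L\subset S\setminus D$ be compact,
and let $\varepsilon>0$. There is a Lipschitz function $\eta:S\to[0,1]$, with
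compact support in $S\setminus D$, such that $\eta=1$ on $L$ and
$\|\nabla\eta\|_{L^2}<\varepsilon$.
\end{lemma}

\begin{proof}
Let $z$ be a local coordinate at a point of $\overline S$. Consider the function
which is $0$ for $|z|\leq\delta^2$, is $1$ outside the disc $|z|<\delta$, and is
affine in $\log|z|$ in between. Its Dirichlet integral is $2\pi/\log(1/\delta)$,
which tends to $0$ with $\delta$. Take the product of such functions over the
finitely many points of $\overline S\setminus S$. Its support is compact, so it
contains finitely many points of $D$, and we cut these off in the same way.
\end{proof}

\subsection{The energy estimate}

Let $(B,\nu)$ be either a countable $\Gamma$-set with the counting measure, or a
finite-dimensional real representation of $\Gamma$ with an invariant Lebesgue
measure.

\begin{defn}\label{def:adm}
Let $U\subset S$ be open and let $k>0$. An admissible family of exponent $k$ on
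$U$ is a continuous function $\tU\times B\to[1,\infty]$,
$(\tau,b)\mapsto u_b(\tau)$, such that:
\begin{enumerate}[(a)]
\item $u_{\gamma b}(\gamma\tau)=u_b(\tau)$ for all $\gamma\in\Gamma$;
\item each $u_b$ is superharmonic, and in particular finite almost everywhere;
\item for each compact $L\subset\tU$, the function $b\mapsto\sup_Lu_b^{-k}$ is
$\nu$-integrable;
\item $Z(\tau):=\int_Bu_b(\tau)^{-k}\,d\nu(b)$ is positive for every
$\tau\in\tU$.
\end{enumerate}
\end{defn}

\begin{notn}
Given an admissible family, we set
\[
v_b=u_b^{-k},\qquad
Q=\int_B\frac{|\nabla v_b|^2}{v_b}\,d\nu(b),\qquad
d\mu_\tau(b)=\frac{v_b(\tau)}{Z(\tau)}\,d\nu(b).
\]
\end{notn}

Each $v_b$ is a convex increasing function of $-u_b$, so it is continuous and
subharmonic. Such a function belongs to $W^{1,2}_{\rm loc}$, and hence $Q$ is
defined almost everywhere. The function $Z$ is continuous by (c). Both $Z$ and
$Q$ descend to $U$, and the probability measures $\mu_\tau$ satisfy
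$\mu_{\gamma\tau}=\gamma_*\mu_\tau$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\int_B|\nabla v_b|\,d\nu(b)\leq(QZ)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:energy}
For every Lipschitz function $\eta$ with compact support in $U$, we have
\[
\int_U\eta^2\,\frac QZ\leq4k^2\int_U|\nabla\eta|^2 .
\]
\end{lemma}

\begin{proof}
If $u$ is smooth, positive and superharmonic, then $v=u^{-k}$ satisfies
\[
\Delta v\geq k(k+1)u^{-k-2}|\nabla u|^2
=\Bigl(1+\frac1k\Bigr)\frac{|\nabla v|^2}{v}.
\]
On the open set where $u_b$ is finite, the mollifications of $u_b$ in a local
coordinate are superharmonic, and they converge to $u_b$ locally uniformly and
in $W^{1,2}_{\rm loc}$. Therefore $v_b$ satisfies the same inequality on this
set, in the sense of measures. The complement has zero area and $\Delta v_b$ is
a positive measure, so the inequality holds on all of $\tU$.

Integrating over $B$, we get $\Delta Z\geq(1+1/k)Q$. In particular, $Q$ is
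locally integrable. By \eqref{eq:CS} and Fubini's theorem, $Z$ belongs to
$W^{1,2}_{\rm loc}$, with $\nabla Z=\int_B\nabla v_b\,d\nu$ and
$|\nabla Z|^2\leq QZ$.

The function $\eta^2/Z$ is continuous, non-negative, compactly supported and of
class $W^{1,2}$. After mollifying, we may use it as a test function. With
$I=\int\eta^2Q/Z<\infty$, we obtain
\[
\Bigl(1+\frac1k\Bigr)I
\leq-\int\nabla Z\cdot\nabla\frac{\eta^2}{Z}
=\int\eta^2\frac{|\nabla Z|^2}{Z^2}-2\int\eta\,\frac{\nabla\eta\cdot\nabla Z}{Z}
\leq I+2I^{1/2}\|\nabla\eta\|_{L^2}.
\]
Hence $I^{1/2}\leq2k\|\nabla\eta\|_{L^2}$.
\end{proof}

\subsection{Almost invariance}

We denote by $\|\mu-\mu'\|$ the $L^1(\nu)$-distance between the densities of
$\mu$ and $\mu'$. The point of the following proposition is that $U$ does not
depend on the admissible family.

\begin{prop}\label{prop:almost}
Let $D\subset S$ be closed and discrete, let $F\subset\Gamma$ be finite, and let
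$k,\varepsilon>0$. There is a relatively compact open subset $U$ of
$S\setminus D$ with the following property. For every admissible family of
exponent $k$ on $U$, there is a point $\tau\in\tU$ such that
\[
\|\gamma_*\mu_\tau-\mu_\tau\|<\varepsilon\qquad\text{for all }\gamma\in F.
\]
\end{prop}

\begin{proof}
The surface $\tS\setminus q^{-1}(D)$ is connected. Choose in it a closed disc
$K$, and a relatively compact connected open set $\Omega$ with smooth boundary
which contains $K$ and the discs $\gamma K$ for $\gamma\in F$. By the Poincar\'e
inequality, there is a constant $C_1$ such that
\begin{equation}\label{eq:poincare}
\sum_{\gamma\in F}\int_K|h(\gamma\tau)-h(\tau)|\leq C_1\int_\Omega|\nabla h|
\qquad\text{for all }h\in W^{1,1}(\Omega).
\end{equation}
Let $\eta$ be as in Lemma \ref{lem:cutoff} for $L=q(\overline\Omega)$, and let
$U$ be a relatively compact open neighborhood of its support in $S\setminus D$.

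Consider an admissible family on $U$. By \eqref{eq:CS}, we have
$\int_B|\nabla(v_b/Z)|\,d\nu\leq2(Q/Z)^{1/2}$. Apply \eqref{eq:poincare} to
$h=v_b/Z$ and integrate over $B$. The fibers of $q|_\Omega$ have bounded
cardinality, so Lemma \ref{lem:energy} gives
\[
\int_K\sum_{\gamma\in F}\|\mu_{\gamma\tau}-\mu_\tau\|
\leq2C_1\int_\Omega\Bigl(\frac QZ\Bigr)^{1/2}
\leq C_2\Bigl(\int_U\eta^2\frac QZ\Bigr)^{1/2}
\leq2kC_2\|\nabla\eta\|_{L^2}.
\]
The constant $C_2$ depends only on $K$, $\Omega$ and $F$. It is therefore enough
to choose $\eta$ so that the right-hand side is smaller than $\varepsilon$ times
the area of $K$.
\end{proof}

\section{Proof of Theorems \ref{thm:sl2} and \ref{thm:tori}}

\subsection{Expansion of holomorphic functions in bracelets}

\begin{lemma}\label{lem:expansion}
There are continuous linear forms $c_b:\cO(X_a)\to\C$, for $b\in\cB$, such that:
\begin{enumerate}[(a)]
\item $h\mapsto\sum_b|c_b(h)|\,w(b)$ is a continuous seminorm on $\cO(X_a)$;
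\item $h(x)=\sum_bc_b(h)\theta_b(x)$ for all $h\in\cO(X_a)$ and $x\in X_a$;
\item $c_{\gamma b}(h\circ\gamma^{-1})=c_b(h)$ for every pure mapping class
$\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $R\geq1$, define a norm on $\C[X(\Sigma)]$ by
$\|\sum_bz_b\theta_b\|_R=\sum_b|z_b|w(b)^R$. The structure constants are
integers, so Proposition \ref{prop:known}(b) gives
\[
\|\theta_b\theta_{b'}\|_R
\leq\sum_{b''}\bigl(|n_{b''}|w(b'')\bigr)^R
\leq\Bigl(\sum_{b''}|n_{b''}|w(b'')\Bigr)^R
=\|\theta_b\|_R\,\|\theta_{b'}\|_R .
\]
Thus the norm is submultiplicative.

Define $\|\cdot\|_R$ on $\C[X_a]$ by the same formula, with $b$ running over
$\cB$. Every multicurve is uniquely a sum $b+p$, where $b\in\cB$ and $p$ is
parallel to the boundary, and $w(b+p)=w(b)w(p)$. On $X_a$, the function
$\theta_p$ is a constant of the form $\prod_i(\lambda_i^{k_i}+\lambda_i^{-k_i})$,
where $\lambda_i+\lambda_i^{-1}=a_i$. Its absolute value is at most $w(p)^R$ for
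all $p$, as soon as $R$ is large enough. For such $R$, the restriction map
$\C[X(\Sigma)]\to\C[X_a]$ does not increase norms, and it has an isometric
linear section. Hence $\|\cdot\|_R$ is submultiplicative on $\C[X_a]$. The
completion $A_R$ is a commutative Banach algebra, whose underlying space is the
weighted $\ell^1$-space on $\cB$.

Choose generators $x_1,\dots,x_N$ of $\C[X_a]$, and let $J$ be the ideal of
their relations. Substituting the $x_i$ into entire power series defines a
continuous homomorphism $\cO(\C^N)\to A_R$ which vanishes on $J\cO(\C^N)$. By
Cartan's Theorem B and the open mapping theorem,
$\cO(X_a)=\cO(\C^N)/J\cO(\C^N)$ as Fr\'echet spaces. We get a continuous
homomorphism $\cO(X_a)\to A_R$ which is the identity on the dense subspace
$\C[X_a]$. Let the $c_b$ be its coordinates. By density, they do not depend on
$R$, and they satisfy (c). Part (a) holds because $w\geq1$.

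Finally, let $x\in X_a$ be the class of a representation $\rho$. Fix generators
of $\pi_1(\Sigma)$. The conjugacy class of a closed curve $c$ contains a word of
length $O(\ell(c))$. Therefore $|\tr\rho(c^n)|\leq2e^{Cn\ell(c)}$, with $C$
independent of $c$ and $n$. It follows that $|\theta_b(x)|\leq w(b)^R$ for all
$b$ if $R$ is large. Both sides of (b) are then continuous in $h$, and they
agree on $\C[X_a]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sl2}}

Let $f$ be a holomorphic function on $(X_a)_S$. We need to show that $f$ is
constant on the fiber over each point $s\in S$. Join $s$, by an irreducible
curve, to a point whose fiber is a different pointed curve. After pulling back
to the normalization of this curve, we may assume that $S$ is a curve.

The map $\tau\mapsto f(\tau,\cdot)$ from $\tS$ to $\cO(X_a)$ is holomorphic. By
Lemma \ref{lem:expansion}, the functions $f_b(\tau):=c_b(f(\tau,\cdot))$ are
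holomorphic, and
\begin{equation}\label{eq:bracelet}
f_{\gamma b}(\gamma\tau)=f_b(\tau),\qquad
\sup_{\tau\in L,\ b\in\cB}|f_b(\tau)|\,e^{\ell(b)/2}<\infty
\end{equation}
for every compact $L\subset\tS$. By part (b) of that lemma, it suffices to prove
that $f_b=0$ for all $b\neq\emptyset$.

Suppose that the $\Gamma$-set
$B=\{b\in\cB\setminus\{\emptyset\}:f_b\neq0\}$ is nonempty. The common zeros of
the $f_b$ with $b\in B$ form a closed, discrete and $\Gamma$-invariant subset of
$\tS$. Let $D$ be its image in $S$. Let $F$ be a finite set of generators of
$\Gamma$, let $k=6g-5+2r$, and let $\varepsilon>0$. Let $U$ be the open set given
by Proposition \ref{prop:almost}.

By \eqref{eq:bracelet}, the function $\sup_b|f_b|$ is locally bounded and
descends to $S$. Since $U$ is relatively compact, there is a constant $M$ such
that
\[
u_b:=M-\log|f_b|\geq1\quad\text{on }\tU,\qquad\text{for all }b\in B .
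\]
This family is admissible of exponent $k$. Indeed, conditions (a) and (b) of
Definition \ref{def:adm} are clear, and (d) holds because $U$ does not meet $D$.
On a compact subset of $\tU$ we have $u_b\geq\max(1,\ell(b)/2-C)$ for some
constant $C$. Hence (c) follows from Proposition \ref{prop:known}(c).

We conclude that, for every $\varepsilon>0$, there is a probability measure on
$B$ which is moved by less than $\varepsilon$ by each element of $F$. Push these
measures forward to the compact space $\PML$, and take a weak limit along a
sequence $\varepsilon\to0$. The limit is a $\Gamma$-invariant probability
measure, in contradiction with Lemma \ref{lem:monodromy}. \qed

\subsection{Proof of the assertion on Laurent expansions in Theorem
\ref{thm:tori}}

The monodromy group may now be amenable, so that almost invariant measures on
its orbits always exist. We use instead measures on a vector space which are
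defined by norms. These cannot spread over many scales.

\begin{lemma}\label{lem:norm}
For every $d\geq1$, there is a constant $C_d>1$ with the following property. Let
$N$ be a norm on a real vector space $V$ of dimension $d$, and let $\mu$ be the
probability measure with density proportional to $(1+N)^{-d-1}$. If
$\gamma\in\GL(V)$ has a complex eigenvalue $\lambda$ with $|\lambda|>C_d$, then
$\|\gamma_*\mu-\mu\|\geq1$.
\end{lemma}

\begin{proof}
By John's theorem, there are linear coordinates on $V$ in which the Euclidean
norm satisfies $|x|\leq N(x)\leq\sqrt d\,|x|$. In these coordinates, the density
of $\mu$ is bounded by $(1+|x|)^{-d-1}$ times a constant depending only on $d$.

Let $\phi:V\to\C$ be an $\R$-linear map of operator norm $1$ such that
$\phi\circ\gamma=\lambda\phi$. Its real or its imaginary part has norm at least
$1/2$, so the set $\{|\phi|<\delta\}$ lies in a slab of width $4\delta$. The set
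$\{|\phi|>1/\delta\}$ lies in $\{|x|>1/\delta\}$. Thus there is a
$\delta\in(0,1)$, depending only on $d$, such that
$P=\{\delta\leq|\phi|\leq1/\delta\}$ has measure $\mu(P)\geq3/4$. Set
$C_d=\delta^{-2}$. Then $\gamma^{-1}P$ is disjoint from $P$, and so
$\gamma_*\mu(P)\leq1/4$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}(1)]
The lattice $\Lambda_0$ depends only on the image of $\Gamma$. By continuity, it
is enough to prove the assertion on the fibers over a dense subset of $S$. A
general linear curve section $S'$ of a dense affine open subset of $S$ is smooth
and connected, and $\pi_1(S')\to\pi_1(S)$ is surjective \cite[Part II,
\S5.1]{GM}. These curves cover a dense subset of $S$. We may therefore assume
that $S$ is a curve.

Let $f$ be a holomorphic function on $T_S$. Let $W$ be the set of nonzero
$m\in\Lambda$ such that $f_m\neq0$, and let $V\subset\Lambda\otimes\R$ be its
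span. The group $\Gamma$ preserves $V$ and the lattice $V\cap\Lambda$, hence
also the Lebesgue measure on $V$. We need to show that all the eigenvalues of
$\Gamma$ on $V$ are roots of unity. Suppose that this is false, and set
$d=\dim V$. By Kronecker's theorem, some element has an eigenvalue of modulus
greater than $1$. A power $\gamma$ of this element has an eigenvalue of modulus
greater than $C_d$.

Consider the points $\tau$ such that the $m\in W$ with $f_m(\tau)\neq0$ do not
span $V$. They form a closed, discrete and $\Gamma$-invariant subset of $\tS$.
Let $D$ be its image in $S$. Let $U$ be given by Proposition \ref{prop:almost}
for $F=\{\gamma\}$, $k=d+1$ and $\varepsilon=1$. By \eqref{eq:laurent}, there is
a constant $M$ such that $\psi_m:=M-\log|f_m|\geq1$ on $\tU$ for all $m\in W$.
For $\tau\in\tU$ and $x\in V$, define
\[
N_\tau(x)=\inf\Bigl\{\sum_{m\in W}|t_m|\,\psi_m(\tau)\ :\
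x=\sum_{m\in W}t_m\,m\Bigr\}.
\]
Here the sums are finite, the $t_m$ are real, and $0\cdot\infty=0$. We have
$N_{\gamma'\tau}(\gamma'x)=N_\tau(x)$ for all $\gamma'\in\Gamma$.

Let us describe $N$ near a point $\tau_0\in\tU$. Choose a basis
$m_1,\dots,m_d\in W$ of $V$ such that $f_{m_i}(\tau_0)\neq0$ for all $i$. On a
small closed disc $L$ centered at $\tau_0$, the sum attached to the expansion of
$x$ in this basis is at most $C|x|$, for a constant $C$. By \eqref{eq:laurent},
we have $\psi_m>C|m|$ on $L$ for all but finitely many $m$. After shrinking $L$,
this inequality also holds for the remaining $m$ with $f_m(\tau_0)=0$. Any $m$
which satisfies the inequality can be replaced by its expansion in the basis,
without increasing the sum.

Thus, on $L$, the infimum involves only a finite set $W_L$ of elements for which
$\psi_m$ is harmonic. It is the value of a linear program, and it is attained by
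a representation supported on a basis of $V$ contained in $W_L$. Consequently,
$N_\tau(x)$ is locally the minimum of finitely many functions which are
continuous in $(\tau,x)$ and harmonic in $\tau$. Moreover, each $N_\tau$ is a
norm, and $N_\tau(x)\geq c|x|$ on $L$ for some $c>0$.

It follows that $u_x(\tau)=1+N_\tau(x)$ is an admissible family of exponent
$d+1$ on $U$, indexed by $B=V$. By the choice of $U$, there is a point $\tau$
with $\|\gamma_*\mu_\tau-\mu_\tau\|<1$. This contradicts Lemma \ref{lem:norm}.
\end{proof}

\subsection{Proof of the Stein criterion in Theorem \ref{thm:tori}}

Suppose that $T_S$ is Stein. Then holomorphic functions separate the points of a
fiber, and part (1) implies that $\Lambda_0=\Lambda$. Let $\zeta$ be an
eigenvalue of an element of $\Gamma$ which acts trivially on $\Lambda/3\Lambda$.
Then $\zeta$ is a root of unity, and $(\zeta-1)/3$ is an algebraic integer all
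of whose conjugates have modulus less than $1$. Hence $\zeta=1$. Thus a subgroup
of finite index of $\Gamma$ acts by unipotent matrices.

Conversely, suppose that a subgroup of finite index acts unipotently. A finite
unramified cover of a complex space is Stein if and only if the space is, so we
may assume that $\Gamma$ itself acts unipotently. By Kolchin's theorem, there is
a $\Gamma$-stable flag $0=\Lambda^0\subset\Lambda^1\subset\dots\subset\Lambda$
whose successive quotients are copies of $\Z$ with the trivial action. Set
$T^i=\Hom(\Lambda^i,\C^*)$. Each map $T^i_S\to T^{i-1}_S$ is a holomorphic
principal $\C^*$-bundle, and $T^0_S=S$ is Stein. By \cite{MM} and induction,
$T_S$ is Stein. \qed

\section{Proof of Theorems \ref{thm:stein}, \ref{thm:pvi} and
\ref{thm:hodge}}\label{sec:proofappl}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
(1) An isotrivial family has finite monodromy. By \eqref{eq:RH}, the moduli
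space then has a finite unramified cover which is biholomorphic to a product of
two affine varieties. Hence it is Stein.

Suppose that the family is not isotrivial. Since $G$ is not abelian, there is a
homomorphism $\SL_2\to G$ with finite kernel. It induces a $\Gamma$-equivariant
morphism of character varieties. This morphism is not constant, as one sees on
diagonal representations. By Theorem \ref{thm:sl2}, every holomorphic function
on $\MdR(C/S,G)$ is constant on its image in each fiber. Therefore holomorphic
functions do not separate points.

(2) By \eqref{eq:RH}, the moduli space is $T_S$ for $\Lambda=H_1(A_s,\Z)$. The
monodromy representation is semisimple, also after passing to a finite \'etale
cover of $S$ \cite[4.2.6]{Del}. Thus it is virtually unipotent if and only if it
is finite, and we conclude by Theorem \ref{thm:tori}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pvi}]
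We use the facts recalled after Context \ref{ctx:pvi}. The Riemann--Hilbert map
is a biholomorphism over the smooth locus of $(X_a)_S$. The space $(X_a)_S$ is
normal, so every holomorphic function on $M$ is the pull-back of a holomorphic
function on $(X_a)_S$. The family $(\mathbb P^1;0,1,t,\infty)$ is not
isotrivial, and the first assertion follows from Theorem \ref{thm:sl2}.

The difference of two holomorphic Hamiltonian systems is a vertical holomorphic
vector field $\xi$ such that $\alpha=\iota_\xi\omega$ is closed on each fiber.
The fibers of $M$ are simply connected, because they are smooth and contain
$\C^2$ as a dense Zariski open subset. Integrating $\alpha$ along the fibers,
starting from the section $\{0\}\times S$ of $\C^2\times S$, we obtain a
holomorphic function on $M$ whose relative differential is $\alpha$. By the
first assertion, $\alpha=0$. Hence $\xi=0$.
\end{proof}

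\begin{proof}[Proof of Theorem \ref{thm:hodge}]
The monodromy group of the Legendre family has finite index in $\SL_2(\Z)$. It
contains a hyperbolic element, so $\Lambda_0=0$. By \eqref{eq:RH} and Theorem
\ref{thm:tori}(1), every holomorphic function on $Y$ is a function of $t$.

Let $\pi:Y\to S$ and $p:E\to S$ be the projections. The vanishing of
$R^i\pi_*\cO_Y$ for $i>0$ is known \cite{La}; we recall the argument. The
morphism $Y\to E$ is a torsor under a line bundle pulled back from $S$, and it
is nontrivial on every fiber of $p$. The direct image of $\cO_Y$ on $E$ is the
increasing union of the bundles $\cA_n=\mathrm{Sym}^n\cA_1$ of functions of
degree at most $n$. On each fiber $E_t$, the bundle $\cA_1$ is the non-split
extension of $\cO$ by $\cO$. By \cite{At}, the restriction of $\cA_n$ to $E_t$
is the indecomposable unipotent bundle of rank $n+1$, and $H^1(E_t,\cA_n)$ is
one-dimensional. The surjection
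$H^1(E_t,\cA_{n+1})\to H^1(E_t,\cA_{n+1}/\cA_n)$ is therefore an isomorphism, so
the map $H^1(E_t,\cA_n)\to H^1(E_t,\cA_{n+1})$ is zero. By cohomology and base
change, the $R^1p_*\cA_n$ are line bundles and the transition maps between them
vanish. Passing to the limit, we get $R^1\pi_*\cO_Y=0$. The direct images in
higher degrees vanish because $p$ has relative dimension one.

Since $S$ is affine, the projection formula gives $H^i(Y,\pi^*\mathcal V)=0$ for
every vector bundle $\mathcal V$ on $S$ and every $i>0$. As $Y$ is a smooth
group scheme over $S$, the bundle $\Omega^1_{Y/S}$ is pulled back from $S$.
Hence each $\Omega^j_Y$ has a finite filtration whose graded pieces are pulled
back from $S$, and $H^i(Y,\Omega^j_Y)=0$ for $i>0$.
\end{proof}

\end{document}
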